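\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\wst}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Compensated compactness of higher degree]{On compensated
compactness of higher degree without the constant rank condition}
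\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which nonlinear functions are weakly continuous along
uniformly bounded sequences subject to a linear differential
constraint. Tartar found necessary algebraic conditions, and Murat
proved them sufficient for constraints of constant rank. We prove
sufficiency, in every dimension and for nonlinearities of every
degree, for a class of constraints whose rank drops on linear
subspaces and on curved hypersurfaces. The class contains the wave,
Maxwell, Dirac and Schr\"odinger equations. Anisotropic scalings and
discontinuous coefficients are allowed. The proof rests on a
multilinear form of spectral synthesis. We apply the result to a
cubic Schr\"odinger system in a rough medium.
\end{abstract}

\maketitle

\section{Introduction}

Approximate solutions of a nonlinear equation often converge only
weakly, and a nonlinear function does not in general commute with
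weak limits. It may do so if the approximations satisfy linear
differential relations which restrict their oscillations. To find all
functions with this property is the basic problem of the compensated
compactness theory of F.~Murat and L.~Tartar \cite{Mur1,Mur2,Tar}.

Let us fix the setting. Given positive integers $a_1,\dots,a_d$, for
$\xi=(\xi^{(1)},\dots,\xi^{(d)})\in\R^d$ and $t>0$ we put
$$
\delta_t\xi=(t^{a_1}\xi^{(1)},\dots,t^{a_d}\xi^{(d)}),\qquad
\rho(\xi)=\sum_{k=1}^d|\xi^{(k)}|^{1/a_k}.
$$
The classical case $a_1=\dots=a_d=1$ will be called \emph{isotropic}.
We write $\hat u(\xi)=\int e^{-2\pi i x\cdot\xi}u(x)\,dx$, and $g(D)$
is the Fourier multiplier with the symbol $g$. The space $H^{-m}$
consists of all $f$ with $(1+\rho)^{-m}\hat f\in L^2(\R^d)$.

Consider a system $\cA$ of finitely many scalar expressions
$$
\cA_s u=\sum_{a\cdot\alpha=m_s}\pa^\alpha(A_{s\alpha}\cdot u),
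\qquad A_{s\alpha}\in\R^N,\quad m_s\geq 1.
$$
Its symbol $A(\xi)$ is the matrix with the rows
$A_s(\xi)=\sum_\alpha(2\pi i\xi)^\alpha A_{s\alpha}$. We put
$$
K(\xi)=\ker A(\xi)\subseteq\C^N .
$$
Thus $K(\delta_t\xi)=K(\xi)$, $K(-\xi)=\overline{K(\xi)}$ and
$K(0)=\C^N$. We are interested in sequences on an open set
$\Omega\subseteq\R^d$ such that
\begin{equation}\label{seq}
u_n\wst u\ \text{ in }L^\infty(\Omega;\R^N),\qquad
(\cA_su_n)\text{ is precompact in }H^{-m_s}_{loc}(\Omega)
\text{ for every }s.
\end{equation}
A continuous function $F:\R^N\to\R$ is \emph{weakly continuous} if
\eqref{seq} implies $F(u_n)\wst F(u)$. The classical result reads as
follows.

\begin{theorem}\label{classical}\cite{Tar,Mur2}
Let $\cA$ be an isotropic system of the first order. If $F$ is weakly
continuous, then $\pa_{\lambda_1}\cdots\pa_{\lambda_r}F=0$ whenever
$\lambda_j\in K(\xi_j)$ for some nonzero, linearly dependent vectors
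$\xi_1,\dots,\xi_r$. The converse holds if $F$ is a quadratic
polynomial, or if $A(\xi)$ has constant rank on $\R^d\setminus\{0\}$.
\end{theorem}

For general weights, the condition takes the form
\begin{equation}\label{res}
\begin{gathered}
\pa_{\lambda_1}\cdots\pa_{\lambda_r}F=0\ \text{ in }\mathcal{D}'(\R^N)
\quad\text{whenever}\\
r\geq2,\quad \xi_j\neq0,\quad \lambda_j\in K(\xi_j),\quad
\xi_1+\dots+\xi_r=0,
\end{gathered}
\end{equation}
where $\pa_\lambda=\lambda\cdot\nabla$ for $\lambda\in\C^N$. We call
\eqref{res} \emph{the resonance condition}. In the isotropic case it
is the condition of Theorem \ref{classical}, since then
$K(t\xi)=K(\xi)$ for all real $t\neq0$.

Theorem \ref{classical} leaves open whether \eqref{res} is sufficient
when the rank varies and $F$ is not quadratic. The constant rank
theory is by now well developed (see \cite{FM,GR}, and the
introduction of \cite{GR} for the state of the problem without that
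assumption). The quadratic theory has been extended to parabolic
scalings and discontinuous coefficients \cite{Pan}. The remaining
results known to us depend on a special structure. Rogers and Temple
\cite{RT} treat the polynomials for which the quadratic theorem can be
iterated. The constraint of separate convexity is studied in
\cite{Mul,LMM}, products of three functions regular along planar
vector fields in \cite{JMR}, and particular trilinear expressions for
the wave equation in \cite{HL}. Note that the rank of a determined
hyperbolic or dispersive system always drops on its characteristic
set.

We shall prove that \eqref{res} characterises the weakly continuous
functions for a class of systems which we call \emph{tame} (Theorem
\ref{main}). Roughly speaking, their rank may drop on finitely many
linear subspaces, and on smooth hypersurfaces which touch no
hyperplane along a curved set. There is no restriction on the
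dimension or on $F$. The class contains the systems of constant rank,
the wave, Maxwell, Dirac and Schr\"odinger equations, and all their
direct sums. It also contains every isotropic system in $\R^3$ and
every system in $\R^2$. The result extends to coefficients which are
merely in $L^2_{loc}$ (Corollary \ref{variable}). We do not obtain it
for all systems; the remaining cases are described in Remark
\ref{open}.

Let us indicate the difficulty. For constant rank, the multilinear
symbol associated with $F$ can be divided by $\xi_1+\dots+\xi_r$,
which amounts to an integration by parts. If the frequencies are
confined to hypersurfaces, the division breaks down where the tangent
hyperplanes are parallel, that is, at the space-time resonances of
\cite{GMS}. We only know that the symbol vanishes there. This is a
problem of spectral synthesis, and synthesis may fail for curved sets
by Schwartz's example \cite[Chapter 7]{Rud}. We shall decompose the
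degenerate resonances according to the common normal. Each fibre is
covered by affine subspaces, for which synthesis holds, and the fibres
can be summed by orthogonality in two of the factors. The summation
is modelled on the classical proof that the diagonal is a set of
synthesis for the tensor algebras of Varopoulos \cite{Var}.

The proof occupies Section 2. In Section 3 we pass to the limit in a
system of three interacting Schr\"odinger waves.

\section{The main result}

We begin with the sets on which the oscillations will be allowed to
live. Points and the whole space count as affine subspaces.

\begin{definition}\label{carrier}
Let $U\subset\R^d$ be an open ball. A nonempty set $X\subseteq U$ is a
\emph{carrier} in $U$ in either of the following cases.
\begin{itemize}
\item $X$ is the intersection of $U$ with an affine subspace. Such a
carrier is called \emph{flat}.
\item $X=\{h=0\}$, where $h\in C^\infty(U;\R)$ has no critical points,
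and for every $y\neq0$ the set $\{\xi\in X:\nabla h(\xi)\parallel y\}$
is covered by finitely many affine subspaces $W$ with
$W\cap U\subseteq X$.
\end{itemize}
\end{definition}

For instance, a hypersurface with a finite-to-one Gauss map is locally
a carrier. Away from the origin, so is a smooth cone which each
hyperplane touches along finitely many rays.

Below, $\cL$ is a finite family of linear subspaces of $\R^d$ which
contains $\{0\}$ and $\R^d$. For $L\in\cL$ we put
$L^\circ=L\setminus\bigcup\{L'\in\cL:L'\subsetneq L\}$.

\begin{definition}\label{tame}
The system $\cA$ is \emph{tame} if there is a family $\cL$ with the
following property. For every $L\in\cL$, each nonzero point of
$L^\circ$ lies in a ball $U$ equipped with carriers $X_1,\dots,X_q$,
$q\geq0$, and smooth functions $\Pi_1,\dots,\Pi_q:U\to\C^{N\times N}$
such that
\begin{itemize}
\item[(i)] if $\xi\in X_i$, then $\Pi_i(\xi)$ is a projection whose
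range is contained in $K(\xi)$;
\item[(ii)] if $\xi\in U\cap L$ and $\lambda\in K(\xi)$, then
$\lambda=\sum_i\Pi_i(\xi)\lambda$, and $\Pi_i(\xi)\lambda=0$ whenever
$\xi\notin X_i$.
\end{itemize}
\end{definition}

The ball can always be shrunk, the carriers which become empty being
discarded. The next proposition provides examples.

\begin{proposition}\label{examples}
The system $\cA$ is tame in each of the following cases.
\begin{itemize}
\item[(a)] For some family $\cL$, the rank of $A$ is locally constant
on $L^\circ$ for all $L\neq\R^d$. The set $G=(\R^d)^\circ$ contains a
relatively closed, possibly empty hypersurface $S$ which is locally a
carrier. The rank is locally constant on $S$ and on $G\setminus S$,
and the orthogonal projection $P(\xi)$ onto $K(\xi)$ extends smoothly
from $G\setminus S$ to $G$.
\item[(b)] $\cA$ is a direct sum of tame systems with the same weights.
\item[(c)] $\cA$ is isotropic and
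$\{\xi\neq0:K(\xi)\neq0\}=\{\xi\neq0:p(\xi)=0\}$, where $p$ is a real
homogeneous polynomial without critical points in
$\C^d\setminus\{0\}$. The rank is locally constant on this set.
\item[(d)] $\cA$ is isotropic and $d=3$, or $d=2$ and the weights are
arbitrary.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Near a point of $L^\circ\setminus S$, take $X_1=U\cap L$ and let
$\Pi_1$ be a smooth extension from $L$ of the orthogonal projection
onto $K$. Near a point of $S$, let $R$ be a smooth extension from $S$
of the orthogonal projection onto $K$, and take
$$
X_1=U,\quad \Pi_1=P,\qquad X_2=U\cap S,\quad \Pi_2=R(I-P).
$$
By continuity $AP=0$ on $U$. Hence $\Pi_2=R-P$ on $S$, and (i), (ii)
follow.

(b) Let $\cL$ consist of all intersections of members of the given
families, and let $\xi\in L^\circ$, $L\in\cL$. In the family of one
summand, choose a minimal member $L_1\supseteq L$. If $\xi$ belonged
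to a member $L'\subsetneq L_1$ of that family, then $\xi\in L\cap L'$
would force $L\subseteq L'$, contrary to minimality. So this summand
provides carriers and matrices near $\xi$ which satisfy (ii) on $L_1$,
and thus on $L$. We extend the matrices by zero and collect them over
the summands.

(c) We use (a) with $\cL=\{\{0\},\R^d\}$ and $P=0$. If $p$ is linear,
then $S$ is flat. Otherwise, for real $y\neq0$, the algebraic set
$\{\nabla p\parallel y\}$ in the complex projective space misses the
zero set of $y\cdot\nabla p$, and is therefore finite. So each
hyperplane touches $S$ along finitely many rays.

(d) The rank is maximal outside a proper algebraic set $\Sigma$. There
$\xi\mapsto K(\xi)$ is a rational map into a Grassmannian. In the
first case we regard it as a map on the projective plane, and in the
second as a map on $\R^2$. After cancelling the common factors of its
Pl\"ucker coordinates, we see that it extends smoothly outside a
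finite set.

In the first case, delete from the projective plane this finite set,
the isolated and singular points of $\Sigma$, and the finitely many
points of each irreducible curve in $\Sigma$ where the rank drops
further. The deleted points give the one-dimensional members of $\cL$.
A line meets an irreducible curve in finitely many points unless it
coincides with it, so (a) applies.

In the second case the finite set is invariant under $\delta_t$, so it
contains at most the origin. The set $\Sigma\setminus\{0\}$ consists
of finitely many orbits $\{\delta_t\xi:t>0\}$, and the rank is
constant on each. An orbit is a half-line or an arc with an injective
Gauss map, so (a) applies again.
\end{proof}

We now introduce the multilinear expressions to be estimated. Fix
$r\geq2$, write $\bxi=(\xi_1,\dots,\xi_r)\in(\R^d)^r$, and equip
$$
\Gamma=\{\bxi:\ \xi_1+\dots+\xi_r=0\}
$$
with the measure $d\xi_1\cdots d\xi_{r-1}$. A tuple
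$v=(v_1,\dots,v_r)$ of scalar or vector valued functions is
\emph{admissible} if $\hat v_j\in C_c^\infty(\R^d)$ and
$\|v_j\|_\infty\leq1$ for all $j$. For a smooth symbol $\sigma$ with
values in the $r$-linear forms, we put
$$
T(\sigma;v)=\int_\Gamma\sigma(\bxi)
\big(\hat v_1(\xi_1),\dots,\hat v_r(\xi_r)\big),\qquad
E(v)=\sum_{j=1}^r\int|\xi|\,|\hat v_j(\xi)|^2d\xi .
$$
For a constant form $M$ we have $T(M;v)=\int M(v_1,\dots,v_r)\,dx$.

For a scalar symbol $\sigma$, let $\|\sigma\|$ be the infimum of the
total variations of the measures $\mu$ on $(\R^d)^r$ such that
$\sigma(\bxi)=\int e^{2\pi i\sum x_j\cdot\xi_j}d\mu$ on $\Gamma$. This
is the Fourier--Stieltjes norm of $\sigma|_\Gamma$. It is
submultiplicative and invariant under affine changes of coordinates in
$\Gamma$. For symbols supported in a fixed compact set, it is
dominated by a $C^k$ norm. Since
$T(\sigma;v)=\iint\prod_j v_j(z+x_j)\,dz\,d\mu$, H\"older's inequality
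gives
\begin{equation}\label{holder}
|T(\sigma;v)|\leq\|\sigma\|\,\|v_i\|_2\|v_j\|_2
\prod_{l\neq i,j}\|v_l\|_\infty,\qquad i\neq j.
\end{equation}
To form-valued symbols we apply this entry by entry.

By a \emph{defect} we mean a functional
$\Delta(v)=\sum_j\int|B_j(\xi)\hat v_j(\xi)|^2d\xi$ with continuous
matrices $B_j$.

\begin{definition}
A symbol $\sigma\in C_c^\infty$ is \emph{negligible} for $\Delta$ if
for every $\eps>0$ there is $C_\eps$ such that
$$
|T(\sigma;v)|\leq\eps E(v)+C_\eps\Delta(v)
\quad\text{for all admissible }v.
$$
It is \emph{negligible near} $\bxi$ if $\varphi\sigma$ is negligible
for some smooth scalar $\varphi$ with $\varphi(\bxi)\neq0$.
\end{definition}

By homogeneity, the bound $\|v_j\|_\infty\leq1$ can be replaced here
by any other fixed bound.

\begin{lemma}\label{local}
If $\sigma$ is negligible and $\varphi$ is a smooth scalar function,
then $\varphi\sigma$ is negligible. A symbol which is negligible near
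each point of its support is negligible.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ has compact support. Then
$T(\varphi\sigma;v)$ is the integral of
$T(\sigma;v_1(\cdot+x_1),\dots,v_r(\cdot+x_r))$ against a finite
measure. Translations of the $v_j$ preserve $E$, $\Delta$ and
admissibility, which proves the first claim. The second follows by a
partition of unity.
\end{proof}

In every dimension, $\theta$ will denote a smooth function with values
in $[0,1]$, equal to one on the unit ball and vanishing outside the
ball of radius two. For an affine subspace $W$ with the orthogonal
projection $p_W$, and for $\eta>0$, put
$$
\chi_{W,\eta}(\xi)=\theta\big((\xi-p_W\xi)/\eta\big).
$$
This is the Fourier transform of a measure of total variation at most
$\|\hat\theta\|_1$. The next lemma is a form of the classical fact
that affine subspaces are sets of synthesis.

\begin{lemma}\label{flat}
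Let $W_1,\dots,W_q$ be affine subspaces of $(\R^d)^r$, and let the
scalar symbol $\sigma\in C_c^\infty$ vanish on each $W_i\cap\Gamma$.
For every $\eps>0$ there is a smooth $\chi$, equal to one near
$\bigcup_iW_i$, such that $\|\sigma\chi\|\leq\eps$.
\end{lemma}

\begin{proof}
Take
$$
\chi=1-\prod_i(1-\chi_{W_i,\eta})
=\sum_i\chi_{W_i,\eta}\prod_{k<i}(1-\chi_{W_k,\eta}).
$$
It suffices to show that $\|\sigma\chi_{W,\eta}\|\to0$ as $\eta\to0$
for $W=W_i$. If $W$ misses $\Gamma$, their distance is positive, and
$\chi_{W,\eta}=0$ on $\Gamma$ for small $\eta$. Otherwise, choose
affine coordinates $(z,z')$ on $\Gamma$ with $W\cap\Gamma=\{z'=0\}$.
Then $\bxi-p_W\bxi=Bz'$ with $B$ linear and injective. A dilation in
$z'$ turns $\sigma\chi_{W,\eta}$ into $\sigma(z,\eta z')\theta(Bz')$.
These functions have a common compact support. They tend to zero in
every $C^k$, because $\sigma(z,0)=0$.
\end{proof}

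The following synthesis theorem is the core of the paper. It concerns
scalar functions.

\begin{theorem}\label{synthesis}
Let $X_j$ be a carrier in the ball $U_j$, $j=1,\dots,r$. Assume that
$0\notin\overline{U_j}$ for at least two indices, and for every $j$
such that $X_j$ is not flat. Put $U=\prod_jU_j$ and $X=\prod_jX_j$.
Then every $\sigma\in C_c^\infty(U)$ which vanishes on $X\cap\Gamma$
is negligible for
$$
\Delta_X(w)=\sum_{j=1}^r\int\dist(\xi,X_j)^2|\hat w_j(\xi)|^2d\xi .
$$
\end{theorem}

\begin{proof}
If $0\notin\overline{U_j}$, then
\begin{equation}\label{high}
\int_{U_j}|\hat w_j|^2d\xi\leq CE(w).
\end{equation}
We insert frequency cutoffs with values in $[0,1]$ into two such
factors, and obtain from \eqref{holder}
\begin{equation}\label{small}
|T(\tau;w)|\leq C\|\tau\|E(w),\qquad\tau\in C_c^\infty(U),
\end{equation}
with $C$ independent of $\tau$ and of the admissible tuple $w$.

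\smallskip
\emph{Step 1: nonresonant and transversal points.}
Let $f\in C_c^\infty(U_j)$ vanish on $X_j$, so that
$|f|\leq C\dist(\cdot,X_j)$. Use \eqref{holder} with $f(D)w_j$ and
with a factor $i\neq j$ for which \eqref{high} holds. For any
$\tau\in C_c^\infty(U)$, we get
$$
|T(f(\xi_j)\tau;w)|\leq C\Delta_X(w)^{1/2}E(w)^{1/2}.
$$
Thus $f(\xi_j)\tau$ is negligible. A symbol which vanishes on $\Gamma$
is trivially negligible. It follows that every $\tau\in C_c^\infty(U)$
is negligible near each point outside $X\cap\Gamma$. By Lemma
\ref{local},
\begin{equation}\label{away}
\text{every $\tau\in C_c^\infty(U)$ vanishing near $X\cap\Gamma$
is negligible.}
\end{equation}
In particular, we may assume that $X\cap\Gamma\neq\emptyset$.

Suppose next that $\bxi\in X\cap\Gamma$ and
\begin{equation}\label{transversal}
T_{\xi_1}X_1+\dots+T_{\xi_r}X_r=\R^d .
\end{equation}
Then the local defining functions of the $X_j$, together with the
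components of $\xi_1+\dots+\xi_r$, have independent differentials at
$\bxi$. By Hadamard's lemma, $\sigma$ is locally a combination of
these functions with smooth coefficients. Hence $\sigma$ is negligible
near $\bxi$.

\smallskip
\emph{Step 2: at most one carrier is not flat.}
We number the factors so that $0\notin\overline{U_1}$ and
$X_j=W_j\cap U_j$ for $j\geq2$, with $W_j$ affine. Consider the affine
subspace
$$
W=\{\bxi\in\Gamma:\ \xi_j\in W_j\text{ for }j\geq2\}
\supseteq X\cap\Gamma .
$$
Let $W'$ be its image under $\bxi\mapsto\xi_1$, and put
$Y=X_1\cap W'$. Let $b$ be a linear right inverse of
$\bxi\mapsto\xi_1$, regarded as a map between the direction spaces of
$W$ and $W'$. The affine map
$$
\Theta\bxi=p_W\bxi+b\big(p_{W'}\xi_1-(p_W\bxi)_1\big)
$$
sends $(\R^d)^r$ to $W$, is the identity on $W$, and satisfies
$(\Theta\bxi)_1=p_{W'}\xi_1$.

Choose $\varphi\in C_c^\infty(U)$ equal to one on $\supp\sigma$, and
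put $\tau=\varphi\,(\sigma\circ\Theta)$. The difference $\sigma-\tau$
vanishes on $W$. It is therefore negligible by Lemma \ref{flat},
\eqref{small} and \eqref{away}.

If $\xi_1\in Y$, then $\Theta\bxi$ lies in $X\cap\Gamma$ or outside
$U$, so $\tau(\bxi)=0$. Taking the Fourier transform in
$\xi'=(\xi_2,\dots,\xi_r)$, we can thus write
$$
\tau(\bxi)=\int g(\xi_1,x')e^{2\pi ix'\cdot\xi'}dx',\qquad
|g(\xi_1,x')|\leq C\dist(\xi_1,Y)(1+|x'|)^{-dr},
$$
where $g(\cdot,x')$ is supported in $U_1$. Let $f$ be smooth, with
values in $[0,1]$, equal to one near $Y$ and supported in the
$\eta$-neighbourhood of $Y$. Then $(1-f(\xi_1))\tau$ is negligible by
\eqref{away}. By the Plancherel theorem and \eqref{high},
$$
\|g(D,x')f(D)w_1\|_2\leq C\eta(1+|x'|)^{-dr}E(w)^{1/2}.
$$
We estimate one more factor in $L^2$ by \eqref{high}, estimate the
others in $L^\infty$, and integrate in $x'$. This gives
$|T(f(\xi_1)\tau;w)|\leq C\eta E(w)$ with $C$ independent of $\eta$.
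Hence $\tau$ is negligible, and so is $\sigma$.

\smallskip
\emph{Step 3: at least two carriers are not flat.}
Let $J$ be the set of their indices, say $1,2\in J$. For $j\in J$
write $X_j=\{h_j=0\}$, and let $\nu_j=[\nabla h_j]$ be the
corresponding smooth map of $U_j$ into the real projective space
$\mathbf{P}^{d-1}$.

Let $Z$ be the set of points near which $\sigma$ is not negligible. It
is compact. By Step 1, it is contained in $X\cap\Gamma$, and
\eqref{transversal} fails on it. Since the $X_j$, $j\in J$, are
hypersurfaces, we conclude that
\begin{equation}\label{normal}
\nu_j(\xi_j)=\nu_1(\xi_1)\qquad\text{for }\bxi\in Z,\ j\in J.
\end{equation}

Fix $\eps>0$. For $y\in\mathbf{P}^{d-1}$, consider the fibre
$Z_y=\{\bxi\in Z:\nu_1(\xi_1)=y\}$. By \eqref{normal} and Definition
\ref{carrier}, it is covered by finitely many products $W$ of affine
subspaces with $W\cap U\subseteq X$. The symbol $\sigma$ vanishes on
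each $W\cap\Gamma$. Lemma \ref{flat} therefore gives a smooth $\chi_y$
such that
$$
\chi_y=1\text{ near }Z_y,\qquad\|\sigma\chi_y\|\leq\eps .
$$
The part of $Z$ outside the interior of $\{\chi_y=1\}$ is compact and
misses $Z_y$. Hence $y$ has an open neighbourhood $O_y$ such that
$\chi_y=1$ near every $\bxi\in Z$ with $\nu_1(\xi_1)\in O_y$.

The cover $(O_y)$ of $\mathbf{P}^{d-1}$ has a positive Lebesgue
number. From a sufficiently fine maximal separated net, we obtain a
finite smooth partition of unity $(\beta_k)$ with
$\supp\beta_k\subset O_{y_k}$, and smooth functions $\tilde\beta_k$
equal to one near $\supp\beta_k$, such that
\begin{equation}\label{overlap}
\sum_k(\beta_k^2+\tilde\beta_k^2)\leq C(d).
\end{equation}
It is essential that this constant does not depend on $\eps$. Put
$$
\Xi(\bxi)=\sum_k\beta_k(\nu_1(\xi_1))\,
\tilde\beta_k(\nu_2(\xi_2))\,\chi_{y_k}(\bxi).
$$
Let $\bxi\in Z$. If $\nu_1(\xi_1)\notin\supp\beta_k$, the first factor
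of the $k$-th term vanishes near $\bxi$. Otherwise the other two
factors equal one near $\bxi$, by \eqref{normal} and the choice of
$O_{y_k}$. Thus $\Xi=1$ near $Z$, and $\sigma(1-\Xi)$ is negligible by
Lemma \ref{local}.

For $j=1,2$, choose $\kappa_j\in C_c^\infty(U_j;[0,1])$ with
$\kappa_j(\xi_j)=1$ on $\supp\sigma$. By \eqref{holder}, the
Cauchy--Schwarz inequality, \eqref{overlap} and \eqref{high},
$$
|T(\sigma\Xi;w)|\leq\eps\sum_k
\|\kappa_1(\beta_k\circ\nu_1)\hat w_1\|_2\,
\|\kappa_2(\tilde\beta_k\circ\nu_2)\hat w_2\|_2\leq C\eps E(w),
$$
with $C$ independent of $\eps$. Hence $\sigma$ is negligible.
\end{proof}

We return to the system $\cA$. Denote by $\cM_r$ the space of complex
$r$-linear forms $M$ on $\C^N$ such that
\begin{equation}\label{null}
M(\lambda_1,\dots,\lambda_r)=0\quad\text{whenever }
\bxi\in\Gamma\setminus\{0\}\text{ and }\lambda_j\in K(\xi_j)
\text{ for all }j.
\end{equation}
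Some of the $\xi_j$ may vanish here, and the corresponding $\lambda_j$
are then arbitrary.

\begin{proposition}\label{onescale}
Let $\cA$ be tame, $M\in\cM_r$ and
$\Phi\in C_c^\infty((\R^d)^r\setminus\{0\})$. Then $\Phi M$ is
negligible for $\Delta(v)=\sum_j\|A\hat v_j\|_2^2$.
\end{proposition}

\begin{proof}
For $\bL=(L_1,\dots,L_r)\in\cL^r$, put
$$
\Delta_{\bL}(v)=\Delta(v)+\sum_{j=1}^r
\int\dist(\xi,L_j)^2|\hat v_j|^2d\xi .
$$
We show by induction on $\sum_j\dim L_j$ that $\Phi M$ is negligible
for $\Delta_{\bL}$. The proposition is the case
$L_1=\dots=L_r=\R^d$.

We first remove the frequencies close to smaller subspaces. Let
$$
\Psi_\eta(\bxi)=\prod_{j=1}^r\ \prod_{L'\in\cL,\ L'\subsetneq L_j}
\big(1-\chi_{L',\eta}(\xi_j)\big).
$$
In the initial case of the induction, the product is empty and
$\Psi_\eta=1$. In general, we expand $1-\Psi_\eta$ as in the proof of
Lemma \ref{flat}. Then $T((1-\Psi_\eta)\Phi M;v)$ becomes a sum of
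terms $T(\Phi M;w)$, one for each pair $(j,L')$. In such a term
$|\hat w_l|\leq|\hat v_l|$ and $\|w_l\|_\infty\leq C$ for all $l$,
with $C$ independent of $\eta$. Moreover,
$\dist(\xi,L')^2\leq2\eta|\xi|$ on $\supp\hat w_j$. The induction
hypothesis, with $L'$ in place of $L_j$, gives
$$
|T(\Phi M;w)|\leq\eps E(v)
+C_\eps\big(\Delta_{\bL}(v)+2\eta E(v)\big),
$$
where $C_\eps$ does not depend on $\eta$. We choose $\eta$ so small
that $2\eta C_\eps\leq\eps$ for all the pairs.

It remains to prove that $\Psi_\eta\Phi M$ is negligible for
$\Delta_{\bL}$ when $\eta$ is fixed. By Lemma \ref{local}, we may work
near a point $\bxi^0\in\Gamma\cap\supp(\Psi_\eta\Phi)$. At least two
of its components are nonzero, and $\xi_j^0$ lies in no member of
$\cL$ strictly contained in $L_j$. For each $j$ we choose a ball
$U_j\ni\xi_j^0$, carriers $X_{ji}$ and matrices $\Pi_{ji}$ as follows.
\begin{itemize}
\item If $\xi^0_j\notin L_j$, the ball is disjoint from $L_j$ and
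there are no carriers.
\item If $\xi_j^0\in L_j^\circ\setminus\{0\}$, we use Definition
\ref{tame}.
\item If $\xi_j^0=0$, then $L_j=\{0\}$. We take the single carrier
$\{0\}$ and the identity matrix.
\end{itemize}
In the first two cases we arrange that $0\notin\overline{U_j}$.
Properties (i) and (ii) hold with $L=L_j$ in all three cases.

Let $\kappa_j\in C_c^\infty(U_j;[0,1])$ equal one near $\xi_j^0$, and
write
\begin{equation}\label{split}
\kappa_j\hat v_j=\sum_i\Pi_{ji}\hat w_{ji}+\hat e_j,\qquad
\hat w_{ji}=\kappa_j\Pi_{ji}\hat v_j,\qquad
\hat e_j=\kappa_j\Big(I-\sum_i\Pi_{ji}^2\Big)\hat v_j .
\end{equation}
All these multipliers are in $C_c^\infty$. So they increase the
$L^\infty$ norms and $E$ by at most a constant factor.

Let $B$ be one of the continuous matrices
$\kappa_j(I-\sum_i\Pi_{ji}^2)$ or
$\dist(\cdot,X_{ji})\kappa_j\Pi_{ji}$. By (i) and (ii), we have
$B(\xi)\lambda=0$ for $\xi\in L_j$ and $\lambda\in K(\xi)$. Therefore,
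for every $\eps'>0$,
$$
|B(\xi)\lambda|^2\leq\eps'|\xi||\lambda|^2
+C_{\eps'}\big(|A(\xi)\lambda|^2+\dist(\xi,L_j)^2|\lambda|^2\big).
$$
For $\xi^0_j\neq0$ this follows from the compactness of
$\supp\kappa_j\times\{|\lambda|=1\}$. For $\xi_j^0=0$ it follows from
$|B(\xi)|\leq|\xi|=\dist(\xi,L_j)$. Consequently,
\begin{equation}\label{errors}
\|e_j\|_2^2+\sum_i\int\dist(\xi,X_{ji})^2|\hat w_{ji}|^2d\xi
\leq C\eps'E(v)+C'_{\eps'}\Delta_{\bL}(v).
\end{equation}

Take a smooth $\varphi$ with $\varphi(\bxi^0)\neq0$, supported where
all $\kappa_j(\xi_j)$ equal one, and insert \eqref{split} into
$T(\varphi M;v)$. A term containing some $e_j$ is at most
$C\|e_j\|_2E(v)^{1/2}$, by \eqref{holder} and \eqref{high}. Each of
the other terms has the form
$$
T\big(\varphi\,M(\Pi_{1i_1}\cdot,\dots,\Pi_{ri_r}\cdot);\,
w_{1i_1},\dots,w_{ri_r}\big).
$$
By (i) and \eqref{null}, every entry of its symbol vanishes on
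$X\cap\Gamma$, where $X=\prod_jX_{ji_j}$. Theorem \ref{synthesis}
bounds the term by
$\eps E(v)+C_\eps\Delta_X(w_{1i_1},\dots,w_{ri_r})$. We now use
\eqref{errors}, choosing $\eps'$ after $C_\eps$, and conclude that
$\varphi M$ is negligible for $\Delta_{\bL}$.
\end{proof}

The weight $|\xi|$ in the definition of $E$ allows us to add these
estimates over all scales.

\begin{proposition}\label{multilinear}
Let $\cA$ be tame, $r\geq2$ and $M\in\cM_r$. If \eqref{seq} holds,
then
$$
M(u_n-u,\dots,u_n-u)\wst0\quad\text{in }L^\infty(\Omega).
$$
\end{proposition}

\begin{proof}
Let $\phi_1,\dots,\phi_r\in C_c^\infty(\Omega)$ and
$z_j=\phi_j(u_n-u)$, where we suppress the index $n$. It is enough to
prove that $\int M(z_1,\dots,z_r)\,dx\to0$.

The $z_j$ are bounded, have a common compact support, and tend to zero
weakly. Hence $\hat z_j\to0$ in $L^2_{loc}$. By the Leibniz rule,
$\cA_sz_j-\phi_j\cA_s(u_n-u)$ is a sum of terms
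$\pa^\alpha(\phi_\alpha\cdot(u_n-u))$ with $\phi_\alpha\in C_c^\infty$
and $a\cdot\alpha<m_s$. These tend to zero in $H^{-m_s}$, so
\eqref{seq} gives
\begin{equation}\label{constraint}
\cA_sz_j\to0\quad\text{in }H^{-m_s}.
\end{equation}

Put $\theta_k=\theta\circ\delta_{2^{-k}}$ and
$I_k=\int M(\theta_k(D)z_1,\dots,\theta_k(D)z_r)\,dx$. For fixed $n$
we have $I_k\to\int M(z_1,\dots,z_r)\,dx$ as $k\to\infty$. Also,
$I_0\to0$ as $n\to\infty$. The function
$$
\Phi(\bxi)=\prod_j\theta(\xi_j)-\prod_j\theta(\delta_2\xi_j)
$$
belongs to $C_c^\infty((\R^d)^r\setminus\{0\})$, and
$$
I_k-I_{k-1}=T\big((\Phi\circ\delta_{2^{-k}})M;\,
\theta_{k+1}(D)z_1,\dots,\theta_{k+1}(D)z_r\big).
$$
We apply Proposition \ref{onescale} to the uniformly bounded functions
$(\theta_{k+1}(D)z_j)\circ\delta_{2^{-k}}$. Both sides of the estimate
acquire the same Jacobian. With $R=2^{1+\max_l a_l}$, we obtain
$$
|I_k-I_{k-1}|\leq\sum_j\int_{|\delta_{2^{-k}}\xi|\leq R}
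\Big(\eps|\delta_{2^{-k}}\xi|\,|\hat z_j|^2
+C_\eps\sum_s2^{-2km_s}|A_s\hat z_j|^2\Big)d\xi .
$$
Fix $\xi$ and sum over those $k\geq1$ for which
$|\delta_{2^{-k}}\xi|\leq R$. Since $|\delta_{1/2}\zeta|\leq|\zeta|/2$,
we have $\sum_k|\delta_{2^{-k}}\xi|\leq2R$. Since
$2^k\geq c(1+\rho(\xi))$ for these $k$, we also have
$\sum_k2^{-2km_s}\leq C(1+\rho(\xi))^{-2m_s}$. Thus
$$
\Big|\int M(z_1,\dots,z_r)\,dx\Big|\leq|I_0|
+2R\eps\sum_j\|z_j\|_2^2
+C'_\eps\sum_{j,s}\|\cA_sz_j\|_{H^{-m_s}}^2 .
$$
We let $n\to\infty$, use \eqref{constraint}, and then let $\eps\to0$.
\end{proof}

We can now characterise the weakly continuous functions.

\begin{theorem}\label{main}
Let $\cA$ be tame. A continuous function $F:\R^N\to\R$ is weakly
continuous if and only if it satisfies the resonance condition
\eqref{res}.
\end{theorem}

\begin{proof}
Necessity follows by Tartar's plane wave argument \cite{Tar}, and does
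not use tameness. Take $\xi_j,\lambda_j$ as in \eqref{res}. For
$z\in\R^N$ and $c_j\in\C$, put
$$
v(x)=z+2\,\mathrm{Re}\sum_{j=1}^rc_j\lambda_je^{2\pi i\xi_j\cdot x}.
$$
The functions $u_n=v\circ\delta_n$ satisfy $\cA u_n=0$ and
$u_n\wst z$. The weak limit of $F(u_n)$ is the mean value of the
almost periodic function $F(v)$. Hence this mean value equals $F(z)$
for all $z$ and $c_j$. The identity is inherited by the mollifications
of $F$. Applying the Wirtinger derivatives $\pa_{c_1}\cdots\pa_{c_r}$
at $c=0$, we obtain \eqref{res} for the mollifications, and so for
$F$.

Conversely, assume \eqref{res} and \eqref{seq}. The mollifications of
$F$ satisfy \eqref{res} and converge locally uniformly, so we may take
$F$ smooth. If $\bxi\in\Gamma\setminus\{0\}$, then \eqref{res} applies
to its nonzero components. Differentiating in the remaining
directions, we find that
\begin{equation}\label{derivatives}
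D^rF(z)\in\cM_r\qquad\text{for all }z\in\R^N,\ r\geq2.
\end{equation}

Let $V\subseteq\R^N$ be spanned by the real and imaginary parts of the
vectors in $\bigcup_{\xi\neq0}K(\xi)$, and put $w_n=p_V(u_n-u)$. The
bilinear form $(I-p_V)\lambda_1\cdot(I-p_V)\lambda_2$ belongs to
$\cM_2$. So Proposition \ref{multilinear} yields
\begin{equation}\label{strong}
u_n-u-w_n\to0\quad\text{in }L^2_{loc}(\Omega).
\end{equation}

Choose finitely many $\lambda_k\in K(\xi_k)$, $\xi_k\neq0$, whose real
and imaginary parts span $V$. Since $\bar\lambda_k\in K(-\xi_k)$,
condition \eqref{res} gives
$$
\sum_k\big(\pa_{\mathrm{Re}\,\lambda_k}^2
+\pa_{\mathrm{Im}\,\lambda_k}^2\big)F=0 .
$$
Hence, for a suitable scalar product on $V$, all the functions
$w\mapsto F(z+w)$ are harmonic on the whole of $V$. By the interior
estimates for harmonic functions, the series
\begin{equation}\label{taylor}
F(u+w_n)=F(u)+\sum_{r\geq1}\frac1{r!}D^rF(u)(w_n,\dots,w_n)
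\end{equation}
converges in $L^\infty(\Omega)$, uniformly in $n$.

The term with $r=1$ tends to zero weakly-$*$. For $r\geq2$, we use
\eqref{derivatives} to expand $D^rF(u(x))$ in a basis of $\cM_r$, with
coefficients in $L^\infty(\Omega)$. Proposition \ref{multilinear} and
\eqref{strong} show that this term also tends to zero weakly-$*$. Thus
\eqref{taylor} gives $F(u+w_n)\wst F(u)$, and \eqref{strong} gives
$F(u_n)\wst F(u)$.
\end{proof}

For the wave equation written as a system for the space-time gradient,
for the Maxwell system with its divergence constraints, and for the
massless Dirac equation, the cubic case takes a particularly simple
form.

\begin{corollary}
Let $\cA$ be isotropic. Assume that $\{\xi\neq0:K(\xi)\neq0\}$ is the
set of nonzero null vectors of a Lorentzian form, and that the rank is
constant on it. A polynomial of degree at most three is weakly
continuous if and only if it is affine in every real direction
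$\lambda\in\bigcup_{\xi\neq0}K(\xi)$.
\end{corollary}

\begin{proof}
The system is tame by Proposition \ref{examples}(c). Each $K(\xi)$ is
spanned by real vectors, so by polarisation the stated property is
\eqref{res} for $r=2$. Three nonzero null vectors with sum zero are
parallel. Hence the case $r=3$ of \eqref{res} follows from the case
$r=2$.
\end{proof}

Next, we allow variable coefficients. The rank and the characteristic
set may depend on $x$ in an arbitrary measurable way.

\begin{corollary}\label{variable}
Assume that
\begin{itemize}
\item \eqref{seq} holds with coefficients
$A_{s\alpha}\in L^2_{loc}(\Omega;\R^N)$;
\item $F(x,z)$ is a Carath\'eodory function, and
$\sup_{|z|\leq R}|F(\cdot,z)|\in L^1_{loc}(\Omega)$ for every $R$;
\item for almost every $x$, the system $\cA^x$ with the coefficients
frozen at $x$ is tame, and $F(x,\cdot)$ satisfies \eqref{res} for
$\cA^x$.
\end{itemize}
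Then $F(\cdot,u_n)\rightharpoonup F(\cdot,u)$ weakly in
$L^1_{loc}(\Omega)$.
\end{corollary}

\begin{proof}
We use the standard localisation of Young measures (cf.\ \cite{FM}).
Pass to any subsequence which generates a Young measure $(\mu_x)$. It
suffices to prove that
\begin{equation}\label{young}
\langle\mu_x,F(x,\cdot)\rangle=F(x,u(x))\quad\text{for a.e. }x.
\end{equation}
Let $Q=(-1,1)^d$. The Lebesgue differentiation theorem holds for the
boxes $x+\delta_tQ$ \cite[Chapter I]{Ste}. Fix a point $x$ at which
the last assumption holds. We also require $x$ to be an $L^2$-Lebesgue
point, with respect to these boxes, of $u$, of all $A_{s\alpha}$, and
of $\langle\mu_\cdot,g\rangle$ for all monomials $g$. Put
$$
v_{n,k}(y)=u_n(x+\delta_{1/k}y),\qquad v_k(y)=u(x+\delta_{1/k}y),
\qquad y\in Q.
$$
For fixed large $k$, the homogeneity of $\cA_s$ and \eqref{seq} give
$$
\sum_\alpha\pa^\alpha\big(A_{s\alpha}(x+\delta_{1/k}\,\cdot)\cdot
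(v_{n,k}-v_k)\big)\to0\quad\text{in }H^{-m_s}_{loc}(Q)
$$
as $n\to\infty$. By a diagonal argument, we choose $n=n(k)$ so that
these expressions tend to zero as $k\to\infty$, and so that
$(v_{n(k),k})$ generates the constant Young measure $\mu_x$.

Now $v_k\to u(x)$ and
$A_{s\alpha}(x+\delta_{1/k}\,\cdot)\to A_{s\alpha}(x)$ in $L^2(Q)$.
Since the $v_{n,k}$ are uniformly bounded, it follows that
$\cA^x_sv_{n(k),k}\to0$ in $H^{-m_s}_{loc}(Q)$. Theorem \ref{main},
applied to $\cA^x$ and $F(x,\cdot)$, gives \eqref{young}.
\end{proof}

We close the section with a comment on what remains open.

\begin{remark}\label{open}
Tameness was used to separate the modes of the system in
\eqref{split}, and twice in Step 3 of Theorem \ref{synthesis}. There
the common normal had to be determined by each of two frequencies, and
its fibres had to be covered by affine subspaces of the carriers. The
first property may fail for curved characteristic sets of codimension
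at least two. The second fails for a hypersurface which touches a
hyperplane along a curved set. Our proof does not decide whether
\eqref{res} is sufficient for bounded sequences in these cases, or
when the modes cannot be separated smoothly along a curved set.
\end{remark}

\section{Application}

Let $d\geq3$, write $x=(t,y)\in\R\times\R^{d-1}$, and let $\nabla$ and
$\dv$ act in $y$. On an open set $\Omega\subseteq\R^d$, consider the
system
\begin{equation}\label{nls}
i\pa_t\psi_j+\dv(b_j\nabla\psi_j)=c_j\cdot Q(\nabla\psi)+f_j,
\qquad j=1,2,3,
\end{equation}
for three complex functions, with the cubic interaction
$$
Q(\nabla\psi)=\big(\pa_{y_1}\psi_1\,\pa_{y_2}\psi_2
-\pa_{y_2}\psi_1\,\pa_{y_1}\psi_2\big)\,\overline{\nabla\psi_3}.
$$
We assume that $c_j\in L^\infty(\Omega;\C^{d-1})$, and that the
functions $b_j\in L^\infty(\Omega)$ are positive and satisfy
\begin{equation}\label{mass}
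\frac1{b_3}\geq\frac1{b_1}+\frac1{b_2}\qquad\text{a.e. in }\Omega.
\end{equation}
Equality in \eqref{mass} is the mass resonance known from the study of
null structures in Schr\"odinger systems \cite{IKS}. No continuity of
the coefficients is required.

\begin{theorem}\label{application}
Let $\psi^n$ solve \eqref{nls} with the sources $f^n$. Assume that
\begin{itemize}
\item $\psi^n\wst\psi$ and $\nabla\psi^n\wst\nabla\psi$ in
$L^\infty(\Omega)$;
\item $f^n\rightharpoonup f$ in $L^2_{loc}(\Omega)$.
\end{itemize}
Then $Q(\nabla\psi^n)\wst Q(\nabla\psi)$, and $\psi$ solves
\eqref{nls} with the source $f$.
\end{theorem}

\begin{proof}
We use the weights $(2,1,\dots,1)$. The fields $v_j^n=\nabla\psi_j^n$
are curl free in $y$. The expressions
$$
i\pa_tv^n_j+\nabla\dv(b_jv^n_j)
$$
are gradients of functions bounded in $L^2_{loc}$, so they are
precompact in $H^{-2}_{loc}$. Taking real and imaginary parts, we
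obtain constraints of the form \eqref{seq}.

Freeze the coefficients, and denote the frequency by
$\xi=(\tau,\zeta)\neq0$. We write a complex direction in the $j$-th
block as $(\lambda,\lambda')$, acting by
$\lambda\cdot\pa_{v_j}+\lambda'\cdot\pa_{\bar v_j}$. The kernel of
this block is
$$
\C(\zeta,0)\ \text{ if }\tau=-2\pi b_j|\zeta|^2,\qquad
\C(0,\zeta)\ \text{ if }\tau=2\pi b_j|\zeta|^2,
$$
and it is trivial otherwise. Away from the origin the two paraboloids
are disjoint, and each has an injective Gauss map. By Proposition
\ref{examples}(a) and (b), the frozen system is tame.

Let us check \eqref{res}. The function $Q$ depends only on $v_1$,
$v_2$ and $\bar v_3$, and it is linear in each of them. The
frequencies attached to these three variables are
$$
(-2\pi b_1|\zeta_1|^2,\zeta_1),\qquad
(-2\pi b_2|\zeta_2|^2,\zeta_2),\qquad
(2\pi b_3|\zeta_3|^2,\zeta_3),\qquad\zeta_j\neq0.
$$
No two of them add up to zero, since $0<b_3<\min(b_1,b_2)$. If all
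three do, then $\zeta_3=-\zeta_1-\zeta_2$ and the expression
\begin{equation}\label{phase}
\begin{split}
&b_1|\zeta_1|^2+b_2|\zeta_2|^2-b_3|\zeta_1+\zeta_2|^2\\
&\qquad=\frac{|b_1\zeta_1-b_2\zeta_2|^2}{b_1+b_2}
+\Big(\frac{b_1b_2}{b_1+b_2}-b_3\Big)|\zeta_1+\zeta_2|^2
\end{split}
\end{equation}
vanishes. By \eqref{mass}, this forces $b_1\zeta_1=b_2\zeta_2$. The
corresponding third derivative of $Q$ is a multiple of
\begin{equation}\label{symbol}
\big(\zeta_1^{(1)}\zeta_2^{(2)}-\zeta_1^{(2)}\zeta_2^{(1)}\big)\zeta_3,
\end{equation}
which is then zero. So Corollary \ref{variable} applies to the real
and imaginary parts of the components of $Q$, and gives
$Q(\nabla\psi^n)\wst Q(\nabla\psi)$. All the other terms in
\eqref{nls} are linear.
\end{proof}

\begin{remark}
Condition \eqref{mass} is optimal. Suppose that the $b_j$ are constant
and that it fails. Take $\zeta_1,\zeta_2$ in the plane of the first
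two coordinates. The expression \eqref{phase} is negative for
$b_1\zeta_1=b_2\zeta_2\neq0$ and positive for $\zeta_1=-\zeta_2\neq0$.
It therefore vanishes somewhere in the connected set
$\{\det(\zeta_1,\zeta_2)>0\}$, where \eqref{symbol} is nonzero. The
plane waves from the proof of Theorem \ref{main} then show that $Q$ is
not weakly continuous.

When equality holds in \eqref{mass}, the expression \eqref{phase}
vanishes to the second order on the resonant set, while \eqref{symbol}
in general vanishes only to the first order. Thus the latter is not a
smooth multiple of the former, and the division in Step 1 of Theorem
\ref{synthesis} is not available. This case is supplied by Step 3.
\end{remark}

\end{document}
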